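\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,times}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\tilde{\mathbb{E}}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\CSP}{\mathrm{CSP}}
\newenvironment{algo}[1]{\par\medskip\hrule\smallskip\noindent\textbf{#1}\par}{\par\smallskip\hrule\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\title{How to Satisfy Constraints against a Semi-Random Adversary\\[6pt]
\large A Classification of Finite-Domain Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kolla, Makarychev, and Makarychev showed that Unique Games is easy if the corrupted constraints occupy random positions, even when everything else is adversarial. We ask which constraint satisfaction problems (CSPs) behave in this way. In the model, an adversary picks a satisfiable instance with $n$ variables and $m$ constraints of arity $k$. Each constraint is marked with probability $\eps$, and the adversary rewrites the marked constraints. We prove two dichotomy theorems for all finite constraint languages.

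For sparse instances, the dividing line is bounded width. For every language of bounded width, we satisfy a $1-O(\eps)$ fraction of the constraints in polynomial time, once $m/n$ exceeds a constant that depends on the language and on $\eps$. In the worst case, the loss can be as large as $1/\log(1/\eps)$. For every other language, the loss does not tend to $0$ with $\eps$, assuming that sparse noisy linear equations are hard.

For dense instances, the dividing line is that of Bulatov and Zhuk. We reduce the semi-random problem to exact satisfiability. Hence every tractable CSP can be solved with loss $O(\eps)$ in polynomial time when $m\geq n^{k/2+O(1)}$, and in subexponential time when $m\geq n^{1+\alpha}$ for any $\alpha>0$.

Finally, we solve $k$-XOR with random noise on an arbitrary hypergraph in time $n^{O(\ell)}$ when $m\geq \tilde\Omega(n(n/\ell)^{k/2-1})$. This matches the known tradeoff for refutation.
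\end{abstract}

\section{Introduction}

In this paper, we study how noise affects the complexity of constraint satisfaction. A problem $\CSP(\Gamma)$ is specified by a finite domain $D$ and a finite set $\Gamma$ of $k$-ary relations on $D$, called the language. An instance has $n$ variables and $m$ constraints, each of which applies a relation from $\Gamma$ to a tuple of variables. The value of an assignment is the fraction of constraints that it satisfies.

Without noise, the picture is complete. Bulatov~\cite{Bul} and Zhuk~\cite{Zhu} proved that satisfiability for $\CSP(\Gamma)$ is either in P or NP-complete. In the first case we call $\Gamma$ \textit{tractable}.

Adversarial noise destroys much of this tractability. Suppose that the instance is only $1-\eps$ satisfiable. Barto and Kozik~\cite{BK16} proved that one can efficiently find a solution of value $1-g(\eps)$, with $g(\eps)\to0$, exactly when $\Gamma$ has \textit{bounded width}, that is, when local consistency checking decides satisfiability (assuming $\mathrm{P}\neq\mathrm{NP}$). Linear equations are tractable but fail this test~\cite{Has}. Even under bounded width, the loss $g(\eps)$ may be far larger than $\eps$. It is $\Omega(\sqrt\eps)$ for 2-SAT~\cite{KKMO} and $\Omega(1/\log(1/\eps))$ for Horn-SAT~\cite{GZ}. These two bounds assume the Unique Games Conjecture~\cite{Kho}, a proof of which was recently announced~\cite{OAI}.

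Kolla, Makarychev, and Makarychev~\cite{KMM} discovered that the hardness of Unique Games depends on the adversary's ability to choose \textit{where} the noise goes. Their ``random edges, adversarial constraints'' model makes sense for every CSP:
\begin{enumerate}
\item \textbf{Instance Selection.} The adversary picks any satisfiable instance of $\CSP(\Gamma)$.
\item \textbf{Marking.} Each constraint is marked independently with probability $\eps$.
\item \textbf{Corruption.} The adversary sees the marks and replaces the relations of the marked constraints with relations of her choice.
\end{enumerate}
They showed that Unique Games can be solved with loss $O(\eps)$ in this model if the average degree is large enough. They also pointed out that noisy linear equations in three or more variables appear to be much harder. This raises the question of which problems become easy, and at what density.

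Our first theorem answers the question for instances with $O(n)$ constraints. Throughout, $O(\eps)$ hides a factor that depends only on $k$ and $|D|$.

\begin{theorem}\label{thm:intro1}
Let $\Gamma$ be a finite language.
\begin{enumerate}
\item If $\Gamma$ has bounded width, then for every $\eps>0$ there are a constant $d_0$ and a randomized polynomial-time algorithm that, given a semi-random instance with $m\geq d_0n$, finds a solution of value $1-O(\eps)$ with probability $1-o(1)$.
\item Otherwise, if sparse noisy linear equations are hard (Assumption~\ref{as:lin}), there is $c_\Gamma>0$ such that for every $\eps>0$ and $d_0$, no polynomial-time algorithm achieves value above $1-c_\Gamma$ on such instances.
\end{enumerate}
\end{theorem}

The theorem follows from Theorems~\ref{thm:sparse} and~\ref{thm:hard}. It shows that the intermediate rates of loss seen in the worst case disappear: the loss is either linear in $\eps$ or bounded away from zero. For Horn-SAT, this is an exponential improvement over the worst case.

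Our second theorem shows that at higher density the noise stops mattering for every language.

\begin{theorem}\label{thm:intro2}
Let $\Gamma$ be tractable, $\eps>0$, and $k+1\leq\ell\leq n$. There is a randomized algorithm that runs in time $n^{O(\ell)}\mathrm{poly}(m)$ and, given a semi-random instance with
$$m\geq C\,n\,(n/\ell)^{\lceil k/2\rceil+3}\log n,\qquad C=C(\Gamma,\eps),$$
finds a solution of value $1-O(\eps)$ with probability $1-o(1)$.
\end{theorem}

So $n^{k/2+O(1)}$ constraints suffice for polynomial time, and $n^{1+\alpha}$ constraints suffice for time $\exp(n^{1-\Omega(\alpha/k)})$. In contrast, general worst-case approximation schemes need about $n^k$ constraints for polynomial time~\cite{AKK} and more than $n^{k-1}$ for subexponential time~\cite{FLP}. The exponent $k/2$ is believed to be necessary already for random linear equations (see~\cite{KMOW}). Tractability is necessary too: for the NP-complete languages, it is NP-hard to reach some constant value below $1$ even when $\eps=0$~\cite{JKK}. Theorem~\ref{thm:intro2} follows from Theorem~\ref{thm:dense}, a reduction that uses the satisfiability algorithm as a black box.

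\textbf{Linear Equations with Random Noise.}
For $k$-XOR on an arbitrary hypergraph, with independently flipped right-hand sides, Guruswami, Hsieh, Kothari, and Manohar~\cite{GHKM} gave a polynomial-time algorithm for $m\geq\tilde\Omega(n^{k/2})$. Refutation algorithms go further: they work in time $n^{O(\ell)}$ for $m\geq\tilde\Omega(n(n/\ell)^{k/2-1})$~\cite{GKM,HKM}. To our knowledge, a matching search algorithm was known only for random hypergraphs~\cite{BHLM}. We give one for all hypergraphs and every noise rate below $1/2$ (Theorem~\ref{thm:xor}).

\textbf{Other Related Work.}
Makarychev, Makarychev, and Vijayaraghavan~\cite{MMV} studied correlation clustering in the model above. Anderson, Manohar, and Xu~\cite{AMX} recently studied general CSPs in a complementary model, in which the hypergraph is random.

\textbf{What We Do Not Prove.}
We do not know whether $\tilde O(n^{k/2})$ constraints suffice for every tractable language. Because of the additive constant in the exponent, the polynomial-time case of Theorem~\ref{thm:intro2} beats $n^k$ only for $k\geq10$; the subexponential case is nontrivial for all $k\geq3$. We make no attempt to optimize $d_0$. Finally, our loss grows with $|D|$, so our results do not subsume those of~\cite{KMM} for Unique Games with large alphabets.

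\subsection{Brief Overview of Techniques}

A convex relaxation can spread the cost of the corrupted constraints thinly over the whole instance, and such a solution is expensive to round. We therefore look for a fractional solution that concentrates its violations on $O(\eps m)$ constraints.

A fractional solution gives a mass $p$ to each local pattern of values. We consider a nonconvex potential, which pays $\log(p+\tau)$ for each pattern that the instance forbids and earns $2\eps\log(p+\tau)$ for \textit{every} pattern. We only need a stationary point. To analyze it, we move toward the planted solution. The payment grows only on marked constraints, while the earnings grow on all constraints. Since the marks are random, the earnings win. It follows that few constraints put noticeable mass on a forbidden pattern, and that almost all constraints put noticeable mass on the planted one. We call this procedure the \textit{filter}.

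In dense instances, the patterns are $k$-tuples of values and the relaxation is sum-of-squares. The filter leaves so few wrong constraints that a random sample of $O(n)$ constraints is essentially satisfiable. We pass this sample to the exact algorithm.

In sparse instances, masses of $k$-tuples have enough freedom to fit the noise, so we use only pairs of values. We run the filter repeatedly, each time forbidding the pairs that do not extend to an allowed tuple. When this process stabilizes, we round the solution to a subinstance that is consistent in the sense of Kozik~\cite{Koz}, and hence satisfiable.

Several ingredients are borrowed. Comparing an SDP optimum with the planted solution, uniformly over all SDP solutions, goes back to~\cite{KMM,MMV}. The small reward in our potential is similar in spirit to the leaky losses used for learning with Massart noise~\cite{DGT}. The rounding in Lemma~\ref{lem:round} adapts that of Barto and Kozik~\cite{BK16}. Lemma~\ref{lem:kikuchi} uses the Kikuchi matrices of~\cite{WEM} with the reweighting of~\cite{HKM}.

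\section{Notation and Preliminaries}

\subsection{Instances and the Model}

By padding with dummy coordinates, we assume that all relations have arity exactly $k\geq2$. We assume that $|D|\geq 2$ and that $\Gamma$ contains the trivial relation $D^k$. An instance has a set $V$ of $n$ variables and a multiset $E$ of $m$ \textit{scopes} $e=(e_1,\dots,e_k)\in V^k$, each with a relation $R_e$. An assignment $x$ satisfies $e$ if $x(e)=(x_{e_1},\dots,x_{e_k})\in R_e$. For a tractable language, a satisfying assignment can be found in polynomial time whenever one exists.

In a semi-random instance, $x^*$ denotes a solution of the original instance, $E_\eps$ is the set of marked scopes, and $Z_e$ is the indicator of $e\in E_\eps$. We write $R_e\subseteq D^k$ for the relation \textit{after} corruption. We use only two facts: $E$ and $x^*$ are fixed before the marks are drawn, and $x^*(e)\in R_e$ for $e\notin E_\eps$. The algorithm is given $\eps$. An upper bound is enough, because the adversary may leave marked constraints unchanged. As is customary, we treat semidefinite programs as exactly solvable.

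\subsection{Bounded Width}

A \textit{polymorphism} of $\Gamma$ is an operation $f:D^r\to D$ that preserves every relation of $\Gamma$ when applied coordinatewise. It is \textit{idempotent} if $f(a,\dots,a)=a$ for all $a$. A language is a \textit{core} if all its unary polymorphisms are bijections. Every language has a unary polymorphism whose image $D_0$ induces a core, and this core has bounded width if the language does. See~\cite{BKW} for background.

Suppose that every scope $e$ carries a set $S_e\subseteq D^k$. A \textit{step} $s=(e,i,j)$ leads from the variable $e_i$ to the variable $e_j$, and its reverse is $-s=(e,j,i)$. For $A\subseteq D$, let $A+s=\{t_j: t\in S_e,\ t_i\in A\}$. A \textit{path} is a sequence of steps, each starting where the previous one ends. We extend the notation to paths in the natural way; in particular, $j\alpha$ is the closed path $\alpha$ repeated $j$ times.

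\begin{theorem}[Kozik~\cite{Koz}]\label{thm:kozik}
Let $\Gamma$ be a core of bounded width. Let $P_v\subseteq D$ and $S_e\subseteq D^k$ be nonempty sets that are closed under the idempotent polymorphisms of $\Gamma$. Suppose that
\begin{enumerate}
\item the projection of $S_e$ to coordinate $i$ is $P_{e_i}$, for all $e$ and $i$; and
\item for every variable $v$, every $a\in P_v$, and all paths $\alpha,\beta$ from $v$ to $v$, there is $j$ such that $a\in\{a\}+j(\alpha+\beta)+\alpha$.
\end{enumerate}
Then some assignment $x$ has $x(e)\in S_e$ for all $e$.
\end{theorem}

\subsection{Probabilistic Tools}

We write $\sigma_e$ for independent uniform signs. Let $X\subseteq\bbR^E$ be bounded. The contraction principle~\cite{LT} states that, for $L$-Lipschitz functions $\varphi_e$,
\begin{equation}\label{eq:contr}
\E\sup_{t\in X}\sum_e\sigma_e\varphi_e(t_e)\leq L\cdot\E\sup_{t\in X}\sum_e\sigma_et_e .
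\end{equation}
If the variables $\xi_e$ are independent and lie in an interval of length $L$, then symmetrization and~(\ref{eq:contr}) give
\begin{equation}\label{eq:symm}
\E\sup_{t\in X}\sum_e(\xi_e-\E\xi_e)\,t_e\leq L\cdot\E\sup_{t\in X}\sum_e\sigma_et_e .
\end{equation}
We also use the matrix Khintchine inequality~\cite{Tro}: for symmetric $N\times N$ matrices $B_e$, we have $\E\|\sum_e\sigma_eB_e\|\leq(2\ln(2N)\,\|\sum_eB_e^2\|)^{1/2}$.

A \textit{pseudo-expectation} of degree $2\ell$ in variables $s_i=\pm1$ is a linear functional $\pE$ on polynomials of degree at most $2\ell$, taken modulo $s_i^2=1$, with $\pE 1=1$ and $\pE f^2\geq0$ whenever $\deg f\leq\ell$. With $N$ variables, one can optimize over these functionals in time $N^{O(\ell)}$. We write $s^T=\prod_{i\in T}s_i$.

\section{The Filter}\label{sec:filter}

In this section, we work with an abstract relaxation. It consists of a compact convex set $\calK$ over which we can optimize linear functions, a set $\calA$ of $Q$ \textit{patterns}, and affine functions $p_{e,a}:\calK\to[0,1]$ for $e\in E$ and $a\in\calA$. We call $p_{e,a}(y)$ the \textit{mass} of $a$ at $e$.

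The planted solution corresponds to a point $y^*\in\calK$ at which all masses are $0$ or $1$. The patterns in $\calA_e^*=\{a:p_{e,a}(y^*)=1\}$ are called \textit{planted}. None of these objects depends on the marks. We measure the ability of the relaxation to fit noise by
$$\calR=\max_{a\in\calA}\ \E\max_{y\in\calK}\sum_e\sigma_e\,p_{e,a}(y).$$

\begin{definition}
Let $\tau\in(0,1]$. The set $E_\eps$ is \textit{$\tau$-typical} if for every $y\in\calK$,
$$\sum_e(Z_e-\eps)\sum_{a\in\calA_e^*}\frac1{p_{e,a}(y)+\tau}\leq\eps m .$$
\end{definition}

\begin{lemma}\label{lem:typical}
If $\calR\leq\eps\tau^2m/(2Q)$, then $E_\eps$ is $\tau$-typical with probability at least $1-\exp(-\eps^2\tau^2m/(2Q^2))$.
\end{lemma}
\begin{proof}
Let $Y$ be the maximum of the left-hand side over $y$. Split the sum according to $a$. The function $1/(p+\tau)$ is $\tau^{-2}$-Lipschitz on $[0,1]$, so (\ref{eq:symm}) and (\ref{eq:contr}) give $\E Y\leq Q\calR/\tau^2\leq\eps m/2$. Changing one $Z_e$ changes $Y$ by at most $Q/\tau$. The lemma follows from McDiarmid's inequality.
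\end{proof}

The filter receives a set $F_e\subseteq\calA$ of \textit{forbidden} patterns for every scope. These sets may depend on the marks in any way. For $\eps\leq1/2$, define
$$\Phi(y)=\sum_{e}\sum_{a\in\calA}c_{e,a}\ln(p_{e,a}(y)+\tau),\qquad c_{e,a}=\mathbf 1[a\in F_e]-2\eps .$$

\begin{algo}{The Filter}
\noindent\textbf{Input:} Sets $F_e$ and parameters $\eps$, $\tau$.

\noindent\textbf{Output:} A point $y\in\calK$.
\begin{enumerate}
\item Start from any $y\in\calK$.
\item Find $y'\in\calK$ that minimizes $\langle\nabla\Phi(y),y'-y\rangle$. If the minimum is at least $-\eps m$, return $y$.
\item Replace $y$ with $y+(\eps\tau^2/Q)(y'-y)$ and go to step 2.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:filter}
The filter stops after $\mathrm{poly}(Q/(\eps\tau))$ iterations. Suppose that $E_\eps$ is $\tau$-typical, and that at most $\eps\tau m/Q$ unmarked scopes have a forbidden planted pattern. Then the output satisfies the following.
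\begin{enumerate}
\item[(a)] At most $10Q\eps m$ scopes have a forbidden pattern of mass at least $\tau$.
\item[(b)] For every $\theta\geq\tau$, at most $10Q\theta m$ scopes have a planted pattern of mass at most $\theta$.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $|c_{e,a}|\leq1$, the second derivative of $\Phi(y+t(y'-y))$ in $t$ is at most $Qm/\tau^2$. So every iteration decreases $\Phi$ by at least $\eps^2\tau^2m/(2Q)$. The range of $\Phi$ has length at most $Qm\ln(2/\tau)$, which bounds the number of iterations.

Let $y$ be the output and write $p_{e,a}=p_{e,a}(y)$. The stopping condition gives $\langle\nabla\Phi(y),y^*-y\rangle\geq-\eps m$, that is,
\begin{equation}\label{eq:stat}
\sum_e\sum_{a\in\calA}c_{e,a}\frac{p_{e,a}}{p_{e,a}+\tau}\leq\eps m+\sum_e\sum_{a\in\calA_e^*}\frac{c_{e,a}}{p_{e,a}+\tau}.
\end{equation}
Define
$$U=\sum_e\sum_{a\in F_e}\frac{p_{e,a}}{p_{e,a}+\tau},\qquad W=\sum_e\sum_{a\in\calA^*_e}\frac1{p_{e,a}+\tau}.$$
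The left-hand side of (\ref{eq:stat}) is at least $U-2Q\eps m$.

On the right-hand side, $c_{e,a}\leq(Z_e-\eps)-\eps$ for all planted patterns, except on at most $\eps\tau m/Q$ scopes. Each exceptional scope adds at most $Q/\tau$ to the sum. By typicality, the right-hand side is thus at most $3\eps m-\eps W$. Therefore,
$$U+\eps W\leq(2Q+3)\,\eps m\leq5Q\eps m .$$
Every scope counted in (a) contributes at least $1/2$ to $U$. Every scope counted in (b) contributes at least $1/(2\theta)$ to $W$. Both claims follow.
\end{proof}

\section{Sparse Instances: Languages of Bounded Width}\label{sec:sparse}

In this section, we prove the following result.

\begin{theorem}\label{thm:sparse}
Let $\Gamma$ have bounded width and let $\eps>0$. There are a constant $d_0=d_0(\Gamma,\eps)$ and a randomized polynomial-time algorithm that, given a semi-random instance with $m\geq d_0n$, finds a solution of value at least $1-13k^2|D|^2\eps$ with probability $1-o(1)$.
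\end{theorem}

We may assume that $\eps\leq1/2$. We replace every relation that is not in $\Gamma$ with the empty relation; this affects only marked scopes. We may also assume that $\Gamma$ is a core. Indeed, we can restrict all relations to $D_0$ and replace $x^*$ with its image in $D_0$.

We use the standard SDP. It has a unit vector $u_0$ and vectors $u_{v,a}$ for $v\in V$ and $a\in D$, subject to
$$\sum_{a\in D}u_{v,a}=u_0,\qquad\langle u_{v,a},u_{v,b}\rangle=0\ \ (a\neq b),\qquad\langle u_{v,a},u_{w,b}\rangle\geq0 .$$
Let $\calK$ be the set of feasible Gram matrices. A pattern is a quadruple $(i,j,a,b)$, where $i,j\in\{1,\dots,k\}$ and $a,b\in D$; we allow $i=j$. Its mass at $e$ is $\langle u_{e_i,a},u_{e_j,b}\rangle$. Thus $Q=k^2|D|^2$. The \textit{patterns of a tuple} $t\in D^k$ are the quadruples $(i,j,t_i,t_j)$. We take $y^*$ to be the integral solution given by $x^*$, so the planted patterns at $e$ are the patterns of $x^*(e)$.

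There are $n|D|$ vectors, each of length at most $1$. By Grothendieck's inequality, $\calR$ is at most $1.79$ times the expected maximum of $4^{n|D|}$ sums of $m$ independent signs. Hence
\begin{equation}\label{eq:groth}
\calR\leq3\sqrt{n|D|m}.
\end{equation}

\begin{definition}
Fix an SDP solution and a threshold $\theta$. A pattern is \textit{heavy} at $e$ if its mass is at least $\theta$. Let $S_e$ be the set of tuples $t\in R_e$ all of whose patterns are heavy. A heavy pattern is \textit{supported} if it is a pattern of some $t\in S_e$. The scope $e$ is \textit{$\theta$-consistent} if all its heavy patterns are supported and none of its patterns has mass in $(\theta^5,\theta)$.
\end{definition}

We first show that consistent scopes can be satisfied. Then we use the filter to make most scopes consistent.

\subsection{Rounding}

\begin{lemma}\label{lem:round}
There is $\theta_0=\theta_0(\Gamma,\eps)\in(0,1/2]$ with the following property. Given an SDP solution and $\theta\leq\theta_0$, we can find in expected polynomial time an assignment that satisfies all but $\eps m$ of the $\theta$-consistent scopes.
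\end{lemma}
\begin{proof}
We consider only $\theta$-consistent scopes. Let $P_v=\{a:\|u_{v,a}\|^2\geq\theta\}$, which is nonempty if $\theta\leq1/|D|$. By consistency, the projection of $S_e$ to the coordinates $(i,j)$ is the set of pairs $(a,b)$ for which $(i,j,a,b)$ is heavy. Taking $i=j$, we see that the projection of $S_e$ to coordinate $i$ is $P_{e_i}$. In particular, $R_e$ is nonempty and so lies in $\Gamma$.

Write $u_{v,A}=\sum_{a\in A}u_{v,a}$. Consider a step $s$ from $v$ to $w$ and a nonempty set $A\subseteq P_v$. Let $B=A+s$, and put
$$f=\langle u_{v,A},u_{w,D\setminus B}\rangle,\qquad g=\langle u_{v,D\setminus A},u_{w,B}\rangle.$$
The SDP constraints give
$$\|u_{w,B}\|^2-\|u_{v,A}\|^2=g-f,\qquad\|u_{w,B}-u_{v,A}\|^2=f+g .$$
No heavy pattern leads from $A$ to $D\setminus B$, so $f\leq|D|^2\theta^5$. We always have $B-s\supseteq A$. Call the pair $(A,s)$ \textit{tight} if $B-s=A$; in this case also $g\leq|D|^2\theta^5$. If $(A,s)$ is not tight, then $g\geq\theta$, and so $g-f\geq\theta/2$ for small $\theta$.

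Choose $\rho\in[0,1)$ uniformly at random, and choose $\lceil1/\theta\rceil$ independent Gaussian vectors. The \textit{level} of $(v,A)$ is $\lfloor2\|u_{v,A}\|^2/\theta+\rho\rfloor$. Its \textit{signature} is the list of signs of the inner products of $u_{v,A}$ with the Gaussian vectors. We make three observations; the implicit constants depend only on $\Gamma$.
\begin{itemize}
\item If $(A,s)$ is not tight, then the step strictly increases the level.
\item If $(A,s)$ is tight, then the level changes with probability $O(\theta^4)$. Since $\|u_{v,A}\|^2\geq\theta$, the angle between $u_{v,A}$ and $u_{w,B}$ is $O(\theta^2)$. So the signature changes with probability $O(\theta)$.
\item Let $A,A'\subseteq P_v$ be nonempty, with $A\not\subseteq A'$. The cosine of the angle between $u_{v,A}$ and $u_{v,A'}$ is at most $\|u_{v,A\cap A'}\|/\|u_{v,A}\|\leq\sqrt{1-\theta}$. So the angle is at least $\sqrt\theta$, and the two signatures agree with probability at most $\exp(-1/(\pi\sqrt\theta))=O(\theta)$.
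\end{itemize}

Delete a scope $e$ if some tight pair $(A,(e,i,j))$ changes the level or the signature. Also delete $e$ if two distinct nonempty subsets of some $P_{e_i}$ have the same signature. Each scope is deleted with probability $O(\theta)$, which is at most $\eps/2$ if $\theta_0$ is small. We repeat the random choices until at most $\eps m$ scopes are deleted.

We claim that the remaining scopes can all be satisfied. Let $v$ be a variable in a remaining scope, let $a\in P_v$, and let $\alpha,\beta$ be paths from $v$ to $v$. Follow the set $\{a\}$ along $\alpha+\beta+\alpha+\beta+\cdots$. The level never decreases and is bounded. So from some point on, all steps are tight and the signature is constant. A signature determines a subset of $P_v$. Hence there is a nonempty set $B$ such that, for all large $j$,
$$\{a\}+j(\alpha+\beta)=\{a\}+j(\alpha+\beta)+\alpha=B .$$
Tight steps can be reversed, so $B-j(\alpha+\beta)=B$ for all $j$. For large $j$, the elements of $B$ are reached from $a$ along $j(\alpha+\beta)$, and therefore $a\in B-j(\alpha+\beta)=B$. We have shown that
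\begin{equation}\label{eq:pq}
a\in\{a\}+j(\alpha+\beta)+\alpha\qquad\text{for all sufficiently large }j .
\end{equation}

Now replace the sets $P_v$ and $S_e$ with their closures under idempotent polymorphisms. The closure of $S_e$ is contained in $R_e$, and its projections are the closures of the sets $P_{e_i}$. Every element of the closure of $P_v$ has the form $h(a_1,\dots,a_r)$, where $a_i\in P_v$ and $h$ is an idempotent polymorphism. Choose one $j$ for which (\ref{eq:pq}) holds for all $a_i$, and apply $h$ coordinatewise to the tuples that witness this. We get (\ref{eq:pq}) for $h(a_1,\dots,a_r)$ in the closed instance.

By Theorem~\ref{thm:kozik}, the remaining scopes form a satisfiable instance of $\CSP(\Gamma)$. Since $\Gamma$ is tractable, we can find a solution.
\end{proof}

\subsection{Making the Scopes Consistent: Proof of Theorem~\ref{thm:sparse}}

Let $J=\lceil Q/\eps\rceil$. We define constants $\bar\theta_r$ and $\tau_r$ for $r=J,J-1,\dots,1$ by
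$$\bar\theta_J=\theta_0,\qquad\tau_r=\bar\theta_r^{\,5^J},\qquad\bar\theta_{r-1}=\frac{\eps\tau_r}{20Q^2}.$$

\begin{algo}{Algorithm for Languages of Bounded Width}
\noindent\textbf{Input:} A semi-random instance and the parameter $\eps$.

\noindent\textbf{Output:} An assignment.
\begin{enumerate}
\item Set $F_e=\varnothing$ for all $e$.
\item For $r=1,\dots,J$:
\begin{itemize}
\item Run the filter with the sets $F_e$ and $\tau=\tau_r$, and obtain an SDP solution $y_r$.
\item Among the numbers $\bar\theta_r^{\,5^j}$ with $0\leq j<J$, choose $\theta_r$ so that at most $\eps m$ scopes have a pattern with mass in $(\theta_r^5,\theta_r)$.
\item Add to each $F_e$ the heavy patterns that are not supported, with respect to $y_r$ and $\theta_r$.
\end{itemize}
\item Take a round $r$ in which at most $\eps m$ of the sets $F_e$ grew. Apply Lemma~\ref{lem:round} to $y_r$ and $\theta_r$.
\end{enumerate}
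\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Both choices in the algorithm are possible. The $J$ candidate intervals $(\theta^5,\theta)$ are disjoint, and each scope has masses in at most $Q$ of them. Likewise, each set $F_e$ grows in at most $Q$ of the $J$ rounds. In both cases, averaging gives a choice that involves at most $Qm/J\leq\eps m$ scopes. Note that $\tau_r\leq\theta_r\leq\bar\theta_r\leq\theta_0$.

Let $d_0=36Q^2|D|/(\eps^2\tau_1^4)$. By (\ref{eq:groth}) and Lemma~\ref{lem:typical}, with probability $1-o(1)$ the set $E_\eps$ is $\tau_r$-typical for all $r$. Assume that this holds.

We show by induction on $r$ that Theorem~\ref{thm:filter} applies in round $r$. In round $1$ nothing is forbidden. Suppose that a planted pattern of an unmarked scope $e$ becomes forbidden in a round $r'<r$. This pattern is unsupported, so $x^*(e)\notin S_e$. But $x^*(e)\in R_e$, and hence some planted pattern at $e$ has mass below $\theta_{r'}$. By part (b) in round $r'$, there are at most $10Q\bar\theta_{r'}m$ such scopes. The numbers $\bar\theta_{r'}$ at least double from one round to the next. So the total over $r'<r$ is at most $20Q\bar\theta_{r-1}m=\eps\tau_rm/Q$, as required.

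Consider the round $r$ chosen in step 3. Discard the following scopes:
\begin{itemize}
\item those in which a previously forbidden pattern has mass at least $\tau_r$; by part (a), there are at most $10Q\eps m$ of them;
\item those with a mass in $(\theta_r^5,\theta_r)$;
\item those whose set $F_e$ grew in this round.
\end{itemize}
In every other scope, a heavy pattern was not forbidden before this round and did not become forbidden in it. It is therefore supported. So at least $(1-(10Q+2)\eps)m$ scopes are $\theta_r$-consistent. By Lemma~\ref{lem:round}, the output has value at least $1-(10Q+3)\eps\geq1-13Q\eps$.
\end{proof}

\subsection{Hardness: Languages of Unbounded Width}

We use the following assumption. For $p=2$, it is a form of the conjectures of Feige~\cite{Fei} and Alekhnovich~\cite{Ale}.

\begin{assumption}\label{as:lin}
Fix a prime $p$ and constants $\eta>0$ and $C$. Consider $Cn$ equations $z_i+z_j+z_l=b$ over $\bbZ/p\bbZ$ on random triples of $n$ variables. No randomized polynomial-time algorithm distinguishes the following cases with advantage $1-o(1)$:
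\begin{enumerate}
\item the right-hand sides come from a random assignment, and then each is resampled uniformly with probability $\eta$;
\item all right-hand sides are uniform and independent.
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:hard}
Suppose that Assumption~\ref{as:lin} holds and that $\Gamma$ does not have bounded width. Then there is $c_\Gamma>0$ such that, for all $\eps>0$ and $d_0$, no randomized polynomial-time algorithm finds a solution of value above $1-c_\Gamma$, with probability $1-o(1)$, for all semi-random instances with $m\geq d_0n$.
\end{theorem}
\begin{proof}
A language of unbounded width pp-constructs linear equations modulo some prime $p$~\cite{BK14,BKW}. This means the following. There are an integer $r$, maps $g:\bbZ/p\bbZ\to D^r$ and $h:D^r\to\bbZ/p\bbZ$, and relations $G_b\subseteq(D^r)^3$ for $b\in\bbZ/p\bbZ$, such that:
\begin{itemize}
\item $z_1+z_2+z_3=b$ implies $(g(z_1),g(z_2),g(z_3))\in G_b$;
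\item $(w_1,w_2,w_3)\in G_b$ implies $h(w_1)+h(w_2)+h(w_3)=b$;
\item $G_b$ is defined by a gadget, that is, a conjunction of relations from $\Gamma$ and equalities, with existentially quantified auxiliary variables.
\end{itemize}
We eliminate the equalities that involve auxiliary variables by substitution. Let $c$ be the total number of $\Gamma$-constraints in the $p$ gadgets.

Given a system of equations, replace each variable with a block of $r$ variables. For every equation, place all $p$ gadgets on its three blocks, with fresh auxiliary variables. The gadget that matches the right-hand side keeps its relations. The constraints of the other gadgets get the trivial relation. Repeat every constraint $d$ times.

We implement the remaining equalities by merging variables. Such an equality involves at most two of the three blocks, and any values of two variables extend to a solution of $z_1+z_2+z_3=b$. So the equality holds for $(g(z_1),g(z_2),g(z_3))$ for \textit{all} $z_1,z_2,z_3$. Thus every assignment obtained through $g$ respects the merges.

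Choose $C=C(p)$ so that in case 2, with probability $1-o(1)$, every assignment violates at least a third of the equations. Choose $d$ so that the new instance has at least $d_0$ constraints per variable, and let $\eta=\eps^{cd}$.

In case 1, the new instance is semi-random. The adversary starts from the instance built from the noiseless system, which is satisfiable. Whenever all $cd$ constraints of an equation are marked, she resamples its right-hand side and rewrites these constraints accordingly. This happens independently for each equation, with probability $\eta$.

In case 2, take any assignment and apply $h$ to its blocks. Every violated equation accounts for at least $d$ violated constraints. So the value is at most $1-1/(3c)$. An algorithm as in the theorem, with $c_\Gamma=1/(3c)$, would therefore distinguish the two cases.
\end{proof}

\section{Dense Instances: Reduction to Satisfiability}\label{sec:dense}

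The theorem in this section holds for every language. Let $\kappa=2\lceil k/2\rceil$.

\begin{theorem}\label{thm:dense}
Let $\Gamma$ be a finite language, $\eps>0$, and $\kappa\leq\ell\leq n$. There is a randomized algorithm with running time $n^{O(\ell)}\mathrm{poly}(m)$ that, given a semi-random instance with $m\geq C(\Gamma,\eps)\,n(n/\ell)^{\kappa/2+3}\log n$, outputs a list of instances of $\CSP(\Gamma)$ on the same variables. With probability $1-o(1)$,
\begin{enumerate}
\item $x^*$ satisfies some instance in the list; and
\item every assignment that satisfies an instance in the list has value at least $1-13|D|^k\eps$ on the input.
\end{enumerate}
\end{theorem}

For tractable $\Gamma$, we run the satisfiability algorithm on each instance in the list. This gives Theorem~\ref{thm:intro2}. To prove Theorem~\ref{thm:dense}, we first bound how well pseudo-expectations fit random signs.

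\begin{lemma}\label{lem:kikuchi}
Let $\kappa$ be even and $\kappa\leq\ell\leq N/2$. Let $T_1,\dots,T_m$ be $\kappa$-element subsets of $\{1,\dots,N\}$, not necessarily distinct. Then
$$\E\max_{\pE}\sum_e\sigma_e\,\pE s^{T_e}\leq O_\kappa\Bigl(\sqrt{m\,\ell\,(N/\ell)^{\kappa/2}\log N}\Bigr),$$
where the maximum is over pseudo-expectations of degree $2\ell$.
\end{lemma}
\begin{proof}
Index matrices by the $\ell$-element subsets of $\{1,\dots,N\}$. Let $A_e(S,S')=1$ if $S\triangle S'=T_e$, and $A_e(S,S')=0$ otherwise. Then $A_e$ is the adjacency matrix of a matching, and it has $M=\binom{\kappa}{\kappa/2}\binom{N-\kappa}{\ell-\kappa/2}$ nonzero entries. The matrix $\Delta=\sum_eA_e^2$ is diagonal, with average diagonal entry
$$\bar d=mM\Big/\binom N\ell\geq m\Bigl(\frac{\ell}{8N}\Bigr)^{\kappa/2}.$$
Let $\Lambda=\Delta+\bar dI$ and $B_e=\Lambda^{-1/2}A_e\Lambda^{-1/2}$.

The matrix $X(S,S')=\pE s^Ss^{S'}$ is positive semidefinite and has unit diagonal. Hence
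$$\sum_e\sigma_e\pE s^{T_e}=\frac1M\Bigl\langle\sum_e\sigma_eA_e,X\Bigr\rangle\leq\frac{\operatorname{tr}\Lambda}{M}\Bigl\|\sum_e\sigma_eB_e\Bigr\|=2m\Bigl\|\sum_e\sigma_eB_e\Bigr\| .$$
Since $\Lambda^{-1}\preceq I/\bar d$, we have $\sum_eB_e^2\preceq\Lambda^{-1/2}\Delta\Lambda^{-1/2}/\bar d\preceq I/\bar d$. The matrix Khintchine inequality now bounds the expected norm by $O(\sqrt{\ell\log N/\bar d})$.
\end{proof}

We introduce a variable $s_{v,a}=\pm1$ for every $v\in V$ and $a\in D$, and let $\calK$ be the set of pseudo-expectations of degree $2\ell$. The patterns are the tuples $t\in D^k$, so $Q=|D|^k$. Their masses are
$$p_{e,t}=\pE\prod_{i=1}^k\frac{1+s_{e_i,t_i}}2 .$$
The product and its complement each equal their own square, so $p_{e,t}\in[0,1]$. The point $y^*$ is evaluation at the signs with $s_{v,a}=1$ if and only if $x_v^*=a$. The only planted pattern at $e$ is then $x^*(e)$.

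Each mass is an average of $2^k$ terms $\pE s^T$ with $|T|\leq k$. Add $\kappa$ dummy variables that are fixed to $1$, and use them to pad every $T$ to size $\kappa$. Lemma~\ref{lem:kikuchi}, with $N=n|D|+\kappa$, gives
\begin{equation}\label{eq:Rdense}
\calR\leq O_\Gamma\Bigl(\sqrt{m\,n\,(n/\ell)^{\kappa/2-1}\log n}\Bigr).
\end{equation}

Set $L=\lceil16n\ln|D|/\eps\rceil$ and $\tau=\ell/(260QL)$.

\begin{algo}{Reduction to Satisfiability}
\noindent\textbf{Input:} A semi-random instance and parameters $\eps$, $\ell$.

\noindent\textbf{Output:} A list of instances of $\CSP(\Gamma)$.
\begin{enumerate}
\item Run the filter with $F_e=D^k\setminus R_e$.
\item Let $E_0$ be the set of scopes $e$ such that $R_e\in\Gamma$ and every forbidden pattern has mass below $\tau$.
\item Repeat $n$ times: sample $L$ constraints uniformly and independently from $E_0$, and list every instance obtained by deleting at most $\ell$ of them.
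\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
We may assume that $13Q\eps\leq1$, since otherwise the list consisting of the empty instance will do. We have $\tau=\Theta(\ell/n)$. By (\ref{eq:Rdense}) and the lower bound on $m$, we get $\calR\leq\eps\tau^2m/(2Q)$ when $C(\Gamma,\eps)$ is large. Also $\tau^2m=\Omega(n)$. So with probability $1-o(1)$, the set $E_\eps$ is $\tau$-typical and has size at most $2\eps m$. No unmarked scope has a forbidden planted pattern, so Theorem~\ref{thm:filter} applies.

By part (a), $|E_0|\geq(1-(10Q+2)\eps)m\geq m/13$. If $x^*$ violates a scope $e\in E_0$, then $x^*(e)$ is forbidden and so has mass below $\tau$. By part (b), there are at most $10Q\tau m$ such scopes. They make up at most a $130Q\tau$ fraction of $E_0$. In one sample, $x^*$ therefore violates at most $130Q\tau L=\ell/2$ constraints in expectation, and at most $\ell$ with probability at least $1/2$. So the first claim fails with probability at most $2^{-n}$.

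Now fix an assignment that violates more than an $\eps$ fraction of $E_0$. By the Chernoff bound, it violates at least $\eps L/2>\ell$ constraints of a given sample, except with probability $e^{-\eps L/8}\leq|D|^{-2n}$. Take a union bound over the $|D|^n$ assignments and the $n$ samples. With probability $1-o(1)$, every assignment that satisfies a listed instance violates at most an $\eps$ fraction of $E_0$. Its value is then at least $1-(10Q+3)\eps\geq1-13Q\eps$.
\end{proof}

\section{Random Noise in Linear Equations}\label{sec:xor}

In this section, we remove the extra factor $(n/\ell)^{O(1)}$ for $k$-XOR with random noise. The adversary picks a set $E$ of $m$ distinct $k$-element subsets of the variables and an assignment $x^*\in\{\pm1\}^n$. Write $\chi_e(x)=\prod_{v\in e}x_v$. We observe $b_e=\nu_e\chi_e(x^*)$, where the signs $\nu_e$ are independent and equal $-1$ with a known probability $\eps$.

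\begin{theorem}\label{thm:xor}
Fix $k\geq2$ and $\eps<1/2$, and let $2k\leq\ell\leq n/2$. There is a randomized algorithm with running time $n^{O(\ell)}$ that, if $m\geq n(n/\ell)^{k/2-1}(\log n)^{c_k}$, finds with probability $1-o(1)$ an assignment $x$ such that $\chi_e(x)=\chi_e(x^*)$ for a $1-o(1)$ fraction of all $e\in E$. Here $c_k$ depends only on $k$.
\end{theorem}

It is not enough to correct most of the equations, because Gaussian elimination tolerates no errors. The algorithm must know which of its corrections it can trust. It learns this by simulating itself on noise that it generates.

\begin{proof}
Let $\calR'=\E\max_{\pE}\sum_e\sigma_e\pE\chi_e$, where the maximum is over pseudo-expectations of a suitable degree $O(\ell)$. If $c_k$ is large enough, then $\calR'\leq m/\log^2n$. For even $k$, this follows from Lemma~\ref{lem:kikuchi}. For odd $k$, it follows from the refutation theorem of Guruswami, Kothari, and Manohar~\cite{GKM}. That theorem states that if $m\geq n(n/\ell)^{k/2-1}(\log n)^{O_k(1)}\gamma^{-5}$, then the maximum is at most $\gamma m$ with probability $1-1/\mathrm{poly}(n)$.

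Assign each equation independently to one of $J=\lceil13(k+1)\ln n\rceil$ groups, uniformly at random. Each group $E_j$ predicts \textit{all} the values $\chi_e(x^*)$, as follows. Choose a uniformly random $z\in\{\pm1\}^n$. Find a pseudo-expectation that maximizes $\sum_{e\in E_j}b_e\chi_e(z)\,\pE\chi_e$. Predict $\chi_e(z)\operatorname{sign}(\pE\chi_e)$ for every $e\in E$, with $\operatorname{sign}(0)=1$.

We first bound the expected number of errors of one group. Let $x'$ be the coordinatewise product of $x^*$ and $z$. Put $t_e=\chi_e(x')\pE\chi_e\in[-1,1]$ and $\xi_e=\nu_e\mathbf 1[e\in E_j]$. The variables $\xi_e$ are independent, with mean $\mu=(1-2\eps)/J$. The objective equals $\sum_e\xi_et_e$, and evaluation at $x'$ is feasible. So at the optimum $\sum_e\xi_e(t_e-1)\geq0$, that is,
$$\mu\sum_e(1-t_e)\leq\sum_e(\xi_e-\mu)t_e-\sum_e(\xi_e-\mu).$$
By (\ref{eq:symm}), the right-hand side has expectation at most $2\calR'$. A wrong prediction at $e$ implies $t_e\leq0$. Hence the expected number of errors is at most $2\calR'/\mu=O(m/\log n)$.

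Now fix the partition into groups. Let $q_e$ be the probability that a group errs at $e$, averaged over the $J$ groups. By Markov's inequality, $\sum_eq_e=o(m)$ for all but a $o(1)$ fraction of partitions. The input of the SDP solver and the error event depend only on $x'$ and the noise, and $x'$ is uniform. So \textit{$q_e$ does not depend on $x^*$}. The algorithm can therefore estimate all the $q_e$ to within $0.05$, with probability $1-o(1)$. To do so, it runs the predictors $O(\log n)$ times on the all-ones assignment with fresh noise.

Keep the equations whose estimate is at most $1/4$. Every discarded equation has $q_e\geq0.2$, so only $o(m)$ equations are discarded. Every kept equation has $q_e\leq0.3$. Given the partition, the groups err independently. By Hoeffding's inequality, their majority vote is wrong at a kept equation with probability at most $e^{-0.08J}\leq n^{-k-1}$. Since $m\leq n^k$, with probability $1-o(1)$ we obtain $\chi_e(x^*)$ exactly for all kept equations. These equations are consistent, and we solve them by Gaussian elimination.
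\end{proof}

\end{document}
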